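# Elliptic Gromov–Witten invariants of toric complete intersections and the faces of the Cayley cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Givental's formula for genus 1 Gromov–Witten invariants is extended to complete intersections of nef divisors in projective toric orbifolds, with no condition on the first Chern class. The answer is an alternating sum of Givental's 1-forms over the faces of the Cayley cone, weighted by the volumes of the dual faces. For Calabi–Yau complete intersections of any dimension we evaluate the sum in closed form. In particular we obtain the formula of Bershadsky–Cecotti–Ooguri–Vafa, with the exponents of all discriminants, for every Batyrev threefold.

## Introduction

The genus 1 Gromov–Witten invariants of a projective manifold are collected in a function $G$ on its cohomology space. When the quantum product is semisimple, the genus 0 theory behaves like an oscillating integral with non-degenerate critical points. Givental [Gi1] proposed to express $G$ through the critical values $u_\alpha$, the Hessians $\Delta_\alpha$ and the first asymptotic coefficients $R_\alpha$:

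$$dG=\sum_\alpha\Big(\frac1{48}\,d\log\Delta_\alpha+\frac12R_\alpha\,du_\alpha\Big).\tag{$*$}$$

He proved this for torus actions with isolated fixed points and isolated one-dimensional orbits. Dubrovin and Zhang [DZ] then treated semisimple quantum cohomology in general, and the formula was extended to all genera in [Gi2, Te, Zo].

A complete intersection $Y$ in a toric variety $X$ usually has no torus action and no semisimple product. At the end of [Gi1] the problem is posed of expressing its elliptic invariants through equivariant genus 0 data of the ambient space.

For Calabi–Yau complete intersections in projective spaces this was done by Zinger [Zi] and Popa [Po]. Kim and Lho [KL] gave another proof by means of quasimaps, which Lho [Lh] applied to products of projective spaces. Fano complete intersections in projective spaces are studied in [GZZ]. In these works the equations are ample, so that the virtual class of genus 1 quasimaps to $Y$ is an Euler class. This breaks down when the equations are only nef, as they are for most Calabi–Yau hypersurfaces of Batyrev. An equation may then have degree zero on an elliptic curve, and the counter-example at the end of [Gi1] shows that the virtual class of $Y$ need not be a multiple of that of $X$.

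We solve the problem for nef equations. Let $Y$ be the transverse zero locus of a section of $V=L_1\oplus\dots\oplus L_l$, where the $L_j$ are nef line bundles on a projective toric orbifold $X$. The fan of the total space $Z$ of $V^*$ fills a convex cone $\sigma$ of dimension $d=\dim Z$, spanned by lattice vectors $b_a$. Its dual $\sigma^\vee$ is the Cayley cone of the equations. We use the following dictionary.

| Combinatorics | Geometry | Mirror |
|---|---|---|
| face $\tau\subset\sigma$ | toric orbifold $Z_\tau$ | $\sum_{b_a\in\tau}q_ax^{b_a}-\log x^{\lambda}$ |
| dual face $\tau^*=\sigma^\vee\cap\tau^\perp$ | orbit in the affinization of $Z$ | |
| a vector $\rho$ inside $\sigma$ | scaling of the fibres of $V^*$ | volume form $x^{\rho}\,d\log x$ |

Let $\operatorname{Vol}(\tau^*)$ be the normalized lattice volume of $\{m\in\tau^*:\langle m,\rho\rangle\le1\}$, with $\operatorname{Vol}(\{0\})=1$. Choose a Euclidean metric, and let $\rho_\tau$ be the projection of $\rho$ to the span of $\tau$. Given a series in $q$, we write $\langle\cdot\rangle_\tau$ for the following operation. Keep the monomials $q^\beta$ with $\beta\neq0$ and $\sum\beta_a=0$, and average their coefficients over $\lambda$ in the unit sphere of the complex span of $\tau$.

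Let $F^Y$ be the genus 1 quasimap potential of $Y$. By wall-crossing it is the genus 1 Gromov–Witten potential of $Y$, evaluated at the $I$-function.

**Theorem 0.1.**
$$dF^Y=\sum_{\tau\subset\sigma}(-1)^{\dim\tau^*}\operatorname{Vol}(\tau^*)\Big\langle\sum_\alpha\Big(\frac1{48}\,d\log\Delta_\alpha+\frac12R_\alpha\,du_\alpha\Big)\Big\rangle_\tau .$$
*The inner sum is the form $(*)$ of the mirror of $Z_\tau$, with the Hessians taken relative to $x^{\rho_\tau}d\log x$.*

For $l=0$ there is one face, and we recover $(*)$. If $X$ is a manifold, the theorem determines all primary elliptic invariants of $Y$ with insertions from $X$ (Corollary 2.2).

In the Calabi–Yau case the averages can be eliminated. In Section 4 we attach to each face certain ratios $D^\circ_p(\tau)$ of minors of an explicit hypergeometric matrix. Put
$$\mathcal E^\circ_\tau(t)=\sum_p t^p\log D_p^\circ(\tau),\qquad P_\tau(t)=\sum_{m\in\tau^*}t^{\langle m,\rho\rangle},$$
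where $m$ runs over lattice points. Both series are rational in $t$.

**Theorem 0.2.** *Suppose that all $b_a$ lie at height one for an integral linear function. Then $F^Y$ is the coefficient of $\varepsilon$ in*
$$\frac12\,e^{-\varepsilon^2\dim Y/24}\,(t^{-1/2}-t^{1/2})^d\sum_{\tau\subset\sigma}\mathcal E^\circ_\tau(t)\,P_\tau(t^{-1}),\qquad t=e^{\varepsilon}.$$

This covers the Batyrev–Borisov complete intersections in all dimensions.

Now let $Y$ be the Batyrev threefold of a reflexive 4-polytope, and let the $b_a$ be all $h+5$ lattice points of the polytope. Write $I_0$ for the holomorphic period, $\xi$ for the mirror map and $J$ for its logarithmic Jacobian. Put $J_\tau=D_1^\circ(\tau)$; this is the Jacobian of the mirror map of $Z_\tau$ in the variables interior to $\tau$. Let $E_\tau$ be the principal $A$-determinant of $\tau$. Let $l^*(\tau^*)$ count the interior lattice points of $\tau^*$ with $\langle m,\rho\rangle=1$.

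**Corollary 0.3.**
$$\begin{aligned}G(\xi)={}&\Big(\frac{\chi(Y)}{24}-\frac{h+3}2\Big)\log I_0-\frac12\log J-\frac12\sum_{\tau\ne\sigma}(-1)^{\dim\tau^*}l^*(\tau^*)\log J_\tau\\&-\frac1{12}\sum_{\tau}(-1)^{\dim\tau^*}\operatorname{Vol}(\tau^*)\log E_\tau .\end{aligned}$$

This is the formula of [BCOV], with the holomorphic ambiguity determined.

*Example.* For the quintic only $\tau=\sigma$ contributes. We get Zinger's formula $-\frac{31}3\log I_0-\frac12\log J-\frac1{12}\log(1-5^5Q)$.

*Example.* For the resolved octic in $\mathbb P(1,1,2,2,2)$ one edge of the polytope has an interior point. Its discriminant is $\Delta_s=1-4Q_2$, and $J_\tau=\Delta_s^{-1/2}$. The dual triangle has volume 16 and three interior points. The edge lies in three 2-faces with $\operatorname{Vol}(\tau^*)=4$ and in three facets with $\operatorname{Vol}(\tau^*)=1$, all with $E_\tau=\Delta_s$. Finally $E_\sigma=\Delta_c\Delta_s^3$, where $\Delta_c$ is the conifold discriminant. Thus $\log\Delta_c$ has the coefficient $-\frac1{12}$, and $\log\Delta_s$ has the coefficient
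$$-\tfrac34-\tfrac1{12}(3-3+12-16)=-\tfrac5{12}.$$
For $2G$ these become the exponents $-1/6$ and $-5/6$ predicted in [CFKM].

Section 1 recalls what we need about toric orbifolds and puts $(*)$ in quasimap form.

In Section 2 we formulate Theorem 0.1 precisely, and in Section 3 we prove it. The proof refines the virtual class by giving the obstruction space a weight of its own.

Theorem 0.2 is proved in Section 4. Both sides are additive under subdivisions of $\sigma$, and this reduces the theorem to the analysis of one critical point.

In Section 5 we deduce Corollary 0.3 and indicate what remains open.

## 1. Quasimaps and Givental's formula for toric orbifolds

**Toric data.** Let $N$ be a lattice of rank $d$ with dual lattice $M$. Let $b_a\in N$, $a\in A$, be distinct vectors generating a $d$-dimensional cone $\sigma$. Given positive heights $\psi_a$, let $\hat\psi$ be the largest homogeneous convex function on $\sigma$ with $\hat\psi(b_a)\le\psi_a$. For generic heights its domains of linearity form a simplicial fan $\Sigma$, whose rays are marked by some of the $b_a$. The heights giving the same marked fan form the *chamber* of $\Sigma$.

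The datum $(N,A,\Sigma)$ defines a toric orbifold $Z\subset[\mathbb C^A/K]$. Here $K$ is the kernel of $(\mathbb C^*)^A\to\mathbb T=N\otimes\mathbb C^*$. The orbifold is proper over $Z_0=\operatorname{Spec}\mathbb C[\sigma^\vee\cap M]$.

The equivariant parameter is $\lambda\in N_{\mathbb C}$. The classes $y_a$ of the coordinate divisors satisfy $\sum y_ab_a=\lambda$, and $y_a=0$ if $b_a$ marks no ray. Degrees of curves are relations $\sum\beta_ab_a=0$, and we put $|\beta|=\sum\beta_a$. All our series in $q^\beta=\prod q_a^{\beta_a}$ are supported in the *Mori cone*, which is dual to the chamber.

A face $\tau\subset\sigma$ inherits a datum in the lattice $N_\tau=N\cap\mathbb R\tau$, and hence an orbifold $Z_\tau$. It also corresponds to an orbit $O_\tau\subset Z_0$ of dimension $e(\tau)=\dim\tau^*$. Over the smallest invariant open set $U_\tau\supset O_\tau$ the coordinates with $b_a\notin\tau$ are invertible. Therefore
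$$[\mathbb C^A/K]\,|_{U_\tau}\cong[\mathbb C^{A_\tau}/K_\tau]\times O_\tau .\tag{1}$$

**Quasimaps.** For $\beta\ne0$ let $\mathcal Q_\beta(Z)$ be the moduli space of unmarked $0^+$-stable genus 1 quasimaps [CCK]. It is proper over $Z_0$ and has virtual dimension $|\beta|$.

The curves have no rational tails, so the relative dualizing sheaf is the pull-back of the Hodge line bundle $\mathcal H$. The class $\omega=c_1(\mathcal H)$ comes from $\overline{\mathcal M}_{1,1}$, and $\omega^2=0$. Using equivariant integrals, put
$$F=\sum_{\beta\neq0}q^\beta\int_{[\mathcal Q_\beta(Z)]^{vir}}1,\qquad H=\sum_{\beta\neq0}q^\beta\int_{[\mathcal Q_\beta(Z)]^{vir}}\omega .$$
We denote the same series for $Z_\tau$ by $F_\tau,H_\tau$.

We use two general facts.

The first is the wall-crossing formula of Ciocan-Fontanine–Kim [CK] and Zhou [Zh, Section 1.11]. It says that $F$ is the genus 1 descendant Gromov–Witten potential at the point $[\hbar I-\hbar]_+$. Here $I$ is the $I$-function, and $-\hbar$ is replaced by the cotangent class. The constructions in its proof commute with the torus action.

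The second is the relation of Dijkgraaf and Witten [DW]. Let $\mathcal M(\xi,\hbar)=1+O(\hbar^{-1})$ be the fundamental solution at a point $\xi$ of the cohomology space, and factor $I=\mathcal M(\xi,\hbar)(\upsilon+O(\hbar))$. Together the two facts give
$$F=G(\xi)-\frac1{24}\log\operatorname{sdet}(\upsilon\,\circ_\xi).\tag{2}$$

**Mirrors.** Let $f=\sum q_ax^{b_a}$ and $S=\mathbb C[\sigma\cap N]$. An element $g\in S[\hbar]$ stands for the integral $\int g\,e^{f/\hbar}x^{-\lambda/\hbar}\,d\log x$. Integration by parts makes $S[\hbar]$ a $\mathbb C[\lambda,\hbar]$-module:
$$\lambda\cdot x^n=\Big(\sum_a q_ax^{b_a}b_a+\hbar n\Big)x^n .$$
This module carries the connection $\hbar q_a\partial/\partial q_a+q_ax^{b_a}$.

Write $n\in\sigma\cap N$ as $\sum n_ab_a$ in the smallest cone of $\Sigma$ containing it, and put $q^n=\prod q_a^{n_a}$. The equivariant orbifold cohomology of $Z$ has the $\mathbb C$-basis
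$$\phi_n=\prod_a y_a^{\lfloor n_a\rfloor}\cdot\mathbf 1_{\sum\{n_a\}b_a}.$$
Define
$$I_n=q^n\sum_k q^k\prod_a\frac{\prod_{c\le0,\ c-k_a\in\mathbb Z}(y_a+c\hbar)}{\prod_{c\le k_a,\ c-k_a\in\mathbb Z}(y_a+c\hbar)}\ \mathbf 1_{\sum\{-k_a\}b_a}.\tag{3}$$
The sum is over $k\in\mathbb Q^A$ such that $\sum k_ab_a=-n$ and the set $A(k)=\{a:k_a\notin\mathbb Z_{\ge0}\}$ indexes a cone of $\Sigma$. For $n=0$ this is the $I$-function of $Z$.

Let $x_\alpha$ be those critical points of $f-\log x^\lambda$ which come from the maximal cones of $\Sigma$ as $q\to0$. Let $u_\alpha$ be the critical values, and $h_\alpha$ the Hessians in the coordinates $\log x$.

The mirror theorem of [CCIT] states that
$$I_n=\mathcal M(\xi(q),\hbar)\,\Theta(q^nx^n).$$
Here $\Theta$ is a graded $\mathbb C[\lambda,\hbar]$-linear isomorphism of the $q$-adically completed module $S[\hbar]$ with the equivariant quantum $D$-module of $Z$. Its reduction $\Theta_0$ at $\hbar=0$ sends $q^nx^n$ to $\phi_n+O(q)$. It also identifies the residue pairing $\sum_\alpha g(x_\alpha)g'(x_\alpha)/h_\alpha$ with the Poincaré pairing.

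A *frame* is a homogeneous $\mathbb C[\lambda,\hbar]$-basis $e=(e_k)$ of $S[\hbar]$. It is *flat* if $\Theta(e)$ does not depend on $q$ and $\hbar$. Up to a common constant, the stationary phase expansions of the integrals of the $e_k$ at the $x_\alpha$ form a matrix
$$\mathcal I=\Psi\,(1+\hbar R+\dots)\,e^{U/\hbar},\qquad U=\operatorname{diag}(u_\alpha).$$
The $R_\alpha$ are the diagonal entries of $R$ in a flat frame.

We write $\equiv$ for equality of 1-forms modulo combinations of the $d\log q_a$ with coefficients independent of $q$. For projective spaces, a quasimap version of $(*)$ appears in [KL].

**Proposition 1.1.**
$$dF\equiv\sum_\alpha\Big(\frac1{48}d\log h_\alpha+\frac12R_\alpha du_\alpha\Big),\qquad dH\equiv\frac1{24}\sum_\alpha du_\alpha .$$

*Proof.* By [Gi1] and its orbifold extension [Zo], formula $(*)$ holds for $Z$ with the following normalization. At a fixed point with tangent weights $w_i$, the value of $R_\alpha$ at $q=0$ is the mean of $-\sum_iB_2(c_i)/2w_i$ over the isotropy group. Here $B_2(c)=c^2-c+\frac16$, and $e^{2\pi\sqrt{-1}c_i}$ are the eigenvalues of a group element.

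At $q=0$ our integrals are products of Gamma functions, and Stirling's formula gives the same value. The differential equation determines the diagonal of $R$ up to constants [Gi1, Proposition 1.1]. Hence the two definitions of $R_\alpha$ agree.

We have $\upsilon=\Theta_0(1)$, and comparison of the pairings gives $h_\alpha=\Delta_\alpha/\upsilon_\alpha^2$. The first formula now follows from (2) and the divisor equation.

Replace $Z$ by $Z\times\mathbb C$, where $\mathbb C$ has weight $w$. Then $F$ changes by $-H/w$, and each $R_\alpha$ changes by $-1/12w$. This gives the second formula. $\square$

## 2. Complete intersections in genus 1

Let $X$ have ray vectors $\bar b_i$, and let $L_j=\mathcal O(\sum_il_{ij}D_i)$ be nef. The total space $Z$ of $V^*$ has the ray vectors $b_i=(\bar b_i,l_{i1},\dots,l_{il})$ together with the last $l$ basis vectors. The sum of these basis vectors is $\rho$. The support $\sigma$ of the fan is convex because the $L_j$ are nef, and $\rho$ lies in its interior.

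We may add to $A$ any further lattice points of $\sigma$. They change the presentation of $Z$, and hence of $X$ and $Y$. The section $s$ defining $Y$ gives a function $W=\langle p,s\rangle$ on $Z_0$, linear in the fibre coordinates $p$.

For $|\beta|=0$, $\beta\ne0$, put
$$N_\beta=(-1)^{c_1(V)\cdot\beta}\deg[\mathcal Q_\beta(Y)]^{vir},\qquad F^Y=\sum_\beta N_\beta q^\beta .$$
Thus the Novikov variables of $Y$ are $Q^\beta=(-1)^{c_1(V)\cdot\beta}q^\beta$.

**Theorem 2.1.** *For $|\beta|=0$ the coefficient $H_{\tau,\beta}$ of $q^\beta$ in $H_\tau$ is a linear function of $\lambda$, and*
$$N_\beta=\sum_{\tau\subset\sigma}(-1)^{e(\tau)}\operatorname{Vol}(\tau^*)\big(\langle F_{\tau,\beta}\rangle_\tau+H_{\tau,\beta}(\rho_\tau)\big).$$

The derivative of $u_\alpha$ with respect to $\lambda$ in the direction $\rho_\tau$ is $-\log x_\alpha^{\rho_\tau}$. So Proposition 1.1 turns this statement into Theorem 0.1.

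*Remarks.* (1) The sum is the same for every metric, although its terms are not. It has the shape of the formula for the stringy Euler number of $Y$ (see [BB]), with genus 1 invariants of $Z_\tau$ in place of its Euler number.

(2) If the $L_j$ are ample and $A$ is minimal, the vectors in a proper face are linearly independent. Only $\tau=\sigma$ then contributes.

(3) Formula (2) applies to $Y$. If $Y$ is a connected Calabi–Yau manifold, presented as in Theorem 0.2, its $I$-function is $I_0+I_1/\hbar+\cdots$, and
$$G(I_1/I_0)=F^Y+\frac{\chi(Y)}{24}\log I_0 .\tag{4}$$

(4) In [Zh] the affine cone over $Y$ is assumed to be a local complete intersection. This is so for hypersurfaces and for general equations of a nef partition. In other cases the cone may have excess dimension inside the unstable locus. One then takes its tangent complex to be the one defined by the equations, as in [KO]. The argument of [Zh] applies unchanged. Its master spaces for $Y$ are closed substacks of those for $X$. The hypothesis serves to make $R\pi_*$ of the tangent complex a perfect obstruction theory, and this remains true because $Y$ is smooth and base points are isolated. Theorems 0.1 and 0.2 and Corollary 0.3 do not use this extension.

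**Corollary 2.2.** *Let $X$ be a toric manifold. For a suitable $A$, Theorem 2.1 determines $G(\xi)$ for all $\xi$ in the image of $H^*(X)\to H^*(Y)$, with degrees counted in $H_2(X)$.*

*Proof.* Include in $A$ the vectors $b_C=\sum_{i\in C}b_i$ and $b_C+b_i$, where $C$ is any cone of the fan of $X$ and $i\in C$. Let $v_C$ (for $|C|\ne1$) and $v_{C,i}$ be the new Novikov variables, and put $D_C=\prod_{i\in C}D_i$. Modulo the old Novikov variables and quadratic terms, the $I$-function of $Y$ is
$$1+\hbar^{-1}\sum v_CD_C+\hbar^{-1}\sum v_{C,i}D_C(D_i-\hbar).$$
To the same order,
$$\xi=\sum v_CD_C+\sum v_{C,i}D_CD_i,\qquad \upsilon=1-\sum v_{C,i}D_C .$$

Since $V$ is convex, $\xi$ and $\upsilon$ come from $X$ to all orders [Ir, Section 2]. The $D_C$ span $H^*(X)$. By the formal implicit function theorem we can therefore make $\upsilon$ a scalar and prescribe $\xi$ modulo divisor classes. Then (2) reads $G(\xi)=F^Y+\frac{\chi(Y)}{24}\log\upsilon$. The divisor equation supplies the remaining directions. $\square$

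## 3. Localization of the total virtual class

Throughout this section $|\beta|=0$.

**The total class.** A virtual class is the intersection of the intrinsic normal cone with the zero section of a vector bundle stack. The cone is invariant under scaling of the fibres. Let an additional $\mathbb C^*$ scale them with weight $z$, and intersect equivariantly [Kr]. For $\mathcal Q=\mathcal Q_\beta(Z)$ we obtain a polynomial $\mathbf s(z)$ with $\mathbf s(0)=[\mathcal Q]^{vir}$. Its other coefficients are the higher-dimensional terms in Siebert's formula [Si]. Write
$$\mathbf s(\zeta+\omega)=\sum_{k\ge0}\zeta^k\,\mathbf s_k,\qquad \mathbf s_k\in A_k^{\mathbb T}(\mathcal Q).$$

The total class commutes with restriction to invariant open sets. If the target is multiplied by a line or a torus $O$, then $\mathcal Q$ is multiplied by $O$, and the obstruction space acquires the summand $T_O\otimes\mathcal H^*$. Hence
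$$\mathbf s(\zeta+\omega)\ \text{ is multiplied by }\ \prod_i(\zeta+w_i),\tag{5}$$
where the $w_i$ are the weights of $T_O$. For a torus they are zero.

Define
$$\mathcal G_\beta(\zeta,\lambda)=\int_{\mathcal Q}(\zeta-\omega)\,\mathbf s(\zeta+\omega)=\sum_{k\ge-1}\zeta^{k+1}\int_{\mathcal Q}(\mathbf s_k-\omega\,\mathbf s_{k+1}),$$
where $\mathbf s_{-1}=0$. Since $[\mathcal Q]^{vir}=\mathbf s_0-\omega\mathbf s_1$, we have
$$\mathcal G_\beta=-H_\beta+\zeta F_\beta+O(\zeta^2).$$
We show that $\mathcal G_\beta$ computes the invariants of $Y$, and that its higher coefficients are determined by the faces of $\sigma$.

**Proposition 3.1.** $N_\beta=\mathcal G_\beta(1,-\rho)$.

*Proof.* Let $\mathcal Q'$ be the moduli space of quasimaps $C\to X$ with a field $p\in H^0(V^*\otimes K_C)$. The function $W$ induces a cosection of its obstruction sheaf, which degenerates exactly along $\mathcal Q_\beta(Y)$. We use the theorem of Chang and Li [CL], in the generality of [KO, Theorem 1.2]. It says that the class localized by this cosection [KiL] is $(-1)^{c_1(V)\cdot\beta}[\mathcal Q_\beta(Y)]^{vir}$.

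Let $\mathbb C^*$ scale $p$ with weight $w$, so that $\lambda=w\rho$. The cosection takes values in the line of weight $w$. It becomes invariant once the obstruction space is twisted by the weight $z=-w$. The normal cone is invariant under this twisted action as well.

So the localized class has an equivariant lift, whose image in $\mathcal Q'$ is the total class $\mathbf s'(z)$ at $w=-z$. The lift has dimension zero and lives on the proper space $\mathcal Q_\beta(Y)$. Hence
$$N_\beta=\int_{\mathcal Q'}\mathbf s'(z)\big|_{w=-z}.$$

Since $K_C$ is the pull-back of $\mathcal H$, the stacks $[\mathcal Q'/\mathbb C^*]$ and $[\mathcal Q/\mathbb C^*]$ are isomorphic, together with their obstruction theories. The isomorphism tensors the universal line bundle by $\mathcal H$. Both actions have the fixed locus $\mathcal Q_\beta(X)$. Thus the localization of $\mathbf s'$ is obtained from that of $\mathbf s$ by the substitution $w\mapsto w+\omega$.

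Let $\sum\zeta^k\gamma_k$, with $\gamma_k\in A_k(\mathcal Q_\beta(X))$, be the localization of $\mathbf s(\zeta+\omega)$ at $w=-\zeta$. Then the localization of $\mathbf s'(z)$ at $w=-z$ is $\sum(z-\omega)^k\gamma_k$. Its integral is $\deg(\gamma_0-\omega\gamma_1)$, and this equals $\mathcal G_\beta(1,-\rho)$. $\square$

**Decomposition along the orbits.** Let $\operatorname{vol}_\tau(\lambda)$ be the equivariant integral of $1$ over $\overline O_\tau$. It equals $\int_{\tau^*}e^{-\langle m,\lambda\rangle}dm$, so that
$$\operatorname{vol}_\tau(-\rho)=(-1)^{e(\tau)}\operatorname{Vol}(\tau^*).$$
Let $\lambda_\tau$ be the orthogonal projection of $\lambda$ to the span of $\tau$.

**Proposition 3.2.** *For any toric datum the $H_{\tau,\beta}$ are linear, and*
$$\mathcal G_\beta(\zeta,\lambda)=\sum_\tau\zeta^{e(\tau)}\big(\zeta\langle F_{\tau,\beta}\rangle_\tau-H_{\tau,\beta}(\lambda_\tau)\big)\operatorname{vol}_\tau(\lambda).$$

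*Proof.* Let $c_k\in A_k^{\mathbb T}(Z_0)$ be the push-forward of $\mathbf s_k-\omega\mathbf s_{k+1}$. By (1) and (5), its restriction to $U_\tau$ is the class $c_{k-e(\tau)}$ of $Z_\tau$. The integral of that class over $(Z_\tau)_0$ is

- $0$ if $e(\tau)>k+1$,
- $-H_{\tau,\beta}$ if $e(\tau)=k+1$,
- $F_{\tau,\beta}$ if $e(\tau)=k$.

The group $A_*^{\mathbb T}(Z_0)$ is generated by the $[\overline O_\tau]$ over the polynomials in $\lambda$. For $m\in\tau^\perp$ the class $\langle m,\lambda\rangle[\overline O_\tau]$ is a combination of smaller orbit closures [Br]. Proceeding from large orbits to small ones, we can therefore write
$$c_k=\sum_\tau f_\tau(\lambda_\tau)\,[\overline O_\tau],$$
where $f_\tau$ is a real polynomial of degree $e(\tau)-k$.

Restrict this identity to $U_\tau$ and integrate. We get $f_\tau$ plus multiples of the $f_{\tau'}$ with $\tau'\subsetneq\tau$. By induction on $\tau$, it follows that $f_\tau=0$ for $e(\tau)>k+1$ and that $f_\tau=-H_{\tau,\beta}$ for $e(\tau)=k+1$. In particular $H_{\tau,\beta}$ is linear.

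For $e(\tau)=k$ the polynomial $f_\tau$ is a constant, and on the span of $\tau$ we find
$$F_{\tau,\beta}(\lambda)=f_\tau-\sum_{\tau'}\frac{H_{\tau',\beta}(\lambda_{\tau'})}{\langle m_{\tau'},\lambda\rangle}.$$
Here $\tau'$ runs over the facets of $\tau$, with primitive inner normals $m_{\tau'}$. Each fraction is integrable on the complex unit sphere. It is odd under the reflection in the span of $\tau'$, so its mean is zero. Thus $f_\tau=\langle F_{\tau,\beta}\rangle_\tau$.

It remains to integrate $\sum\zeta^{k+1}c_k$ over $Z_0$. $\square$

**Proof of Theorem 2.1.** Put $\zeta=1$ and $\lambda=-\rho$ in Proposition 3.2, and apply Proposition 3.1. $\square$

## 4. A mirror theory for Calabi–Yau cones

In this section $(N,A,\Sigma)$ is any toric datum with a linear function $\deg:N\to\mathbb Z$ such that $\deg b_a=1$ for all $a$. Then $|\beta|=0$ for all $\beta$, and the $x_\alpha$ are all the critical points. We put $\lambda_0=\deg\lambda$ and $\mathcal G=\sum q^\beta\mathcal G_\beta$.

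**Determinants of the mirror map.** The series $I_n$ is homogeneous of degree $\deg n$. Expand it in $\hbar^{-1}$, put $\hbar=1$ and write
$$I_n=\sum_{n'}\Pi_{nn'}\phi_{n'} .$$
Define $D_p$ by requiring that $D_0D_1\cdots D_p$ be the principal minor of $\Pi$ on the lattice points of degree $\le p$.

In the factorization $I_n=\mathcal M\,\Theta(q^nx^n)$, the map $\Theta$ does not raise the cohomological degree, while $\mathcal M-1$ raises it. Hence $D_p$ is the determinant of $\Theta_0$ in degree $p$. It is a series with constant term 1.

Using only the lattice points interior to $\sigma$, define $D^\circ_p$ in the same way. Put
$$\mathcal E=\sum_p t^p\log D_p,\qquad \mathcal E^\circ=\sum_p t^p\log D_p^\circ,\qquad(1-t)^d\mathcal E=\sum_p t^p\log\delta_p .$$
A subscript $\tau$ refers to the datum of a face.

The ring $S$ is Cohen–Macaulay. At $\hbar=0$ it is finite, and hence free, over $\mathbb C[\lambda]$ unless the components of $\sum q_ax^{b_a}b_a$ have a common zero on $\operatorname{Proj}S$. Let $E$ be the resultant of these components. It is the principal $A$-determinant relative to the lattice $N$ [GKZ, Chapter 10]. We divide it by a monomial so that its constant term is 1.

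For $E\ne0$ the Koszul complex of $\lambda$ resolves $S/\lambda S$. Its monomial bases define a volume element $\kappa_p$ in $(S/\lambda S)_p$. The determinant of $\Theta_0$ on the degree $p$ part of the Koszul complex is $\delta_p$. So, up to a constant and a monomial,
$$\delta_p=\kappa_p/e^{(p)}\quad\text{for a flat frame }e,\tag{6}$$
where $e^{(p)}$ is the wedge product of the elements of degree $p$.

For large $p$ the complex is exact, and Cayley's formula [GKZ, Chapter 3] gives $\delta_p=1/E$. Thus $(1-t)^d\mathcal E$ is rational in $t$, with at most a simple pole at $t=1$ and no other finite pole.

Let $C_\tau(\lambda)=\sum_{m\in\tau^*\cap M}e^{-\langle m,\lambda\rangle}$, and define
$$\mathcal B(\zeta,\lambda)=\exp\Big(\frac{d\zeta}2-\frac{d\zeta^2+2\zeta\lambda_0}{24}\Big)\,(1-e^{-\zeta})^d\sum_\tau\mathcal E^\circ_\tau(e^{-\zeta})\,C_\tau(\lambda).$$
Here $d=\operatorname{rank}N$. The sum is modelled on the formula of [BL] for genera of toric varieties. Its expansion into homogeneous functions of $(\zeta,\lambda)$ begins in degree $-1$. Let $\mathcal B^{(1)}$ be the term of degree 1.

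**Theorem 4.1.** $\ \mathcal G=-\frac12\mathcal B^{(1)}$.

By Proposition 3.1, $F^Y$ is then the coefficient of $\varepsilon$ in $\frac12\mathcal B(-\varepsilon,\varepsilon\rho)$. Since $\deg\rho=l$ and $d-2l=\dim Y$, this is Theorem 0.2.

Let $\mathcal K_\beta$ be the coefficient of $q^\beta$ in $\mathcal G+\frac12\mathcal B^{(1)}$. We prove in four steps that it vanishes.

**Step 1. Subdivisions.** Let $\psi$ be rational heights in the closure of the chamber. The function $\hat\psi$ divides $\sigma$ into cells $\pi$, which are unions of cones of $\Sigma$. Each cell carries a datum with
$$A_\pi=\{a:\ b_a\in\pi,\ \psi_a=\hat\psi(b_a)\}.$$

**Proposition 4.2.** *If $\sum\psi_a\beta_a=0$, then $\mathcal K_\beta=\sum_\pi\mathcal K_{\pi,\beta}$. The sum is over the maximal cells for which $A_\pi$ contains the support of $\beta$.*

*Proof.* For a maximal cell let $\ell_\pi$ be the linear function equal to $\hat\psi$ on $\pi$. After rescaling $\psi$, the monomials in the coordinates of $\mathbb C^A$ with exponents $\psi_a-\ell_\pi(b_a)$ are sections of one line bundle. They have no common zero on $Z$.

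On a quasimap of degree $\beta$ this bundle has total degree zero and non-negative degree on every component. So one of the sections vanishes nowhere on the curve. Hence $\mathcal Q_\beta(Z)$ is covered by the open sets $\mathcal Q_\beta(Z_\pi)$. On the intersection of two of them the ratio of the sections is an invertible function of non-zero weight, so the intersection has no fixed points. Localization now gives the additivity of $\mathcal G_\beta$.

To treat $\mathcal B$, discard all monomials $q^{\beta'}$ with $\sum\psi_a\beta'_a>0$. Suppose that the term $k$ of (3) survives and involves $\phi_{n'}$. Then the smallest cone of $\Sigma$ containing $n'$ contains the cone $A(k)$. For any maximal cell $\pi\ni n'$, the $\psi$-degree of the term is
$$\sum_{a\notin A(k)}k_a\big(\psi_a-\ell_\pi(b_a)\big)+\big(\hat\psi(n)-\ell_\pi(n)\big).$$
All summands are non-negative. Therefore $n\in\pi$, and $k$ is supported on $A_\pi$.

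Pairing the relation $\sum k_ab_a=-n$ with elements of $\sigma^\vee$ gives the same conclusion for each face of $\sigma$ containing $n'$. So the conclusion holds for the smallest cell containing $n'$.

Thus $\Pi$ becomes block triangular, and its diagonal blocks are the interior matrices of the cells of all dimensions. Consequently $\mathcal E_\tau^\circ$ becomes the sum of the $\mathcal E^\circ_{\pi'}$ over the cells $\pi'$ interior to $\tau$.

For such a cell, the cones $\pi+\mathbb R\pi'$ with $\pi\supset\pi'$ maximal subdivide $\sigma+\mathbb R\tau$. By Brion's formula, $C_\tau$ is the sum of the generating functions of their dual cones. This gives the additivity of $\mathcal B$. $\square$

For linear $\psi$ the same argument shows that $\mathcal E=\sum_\tau\mathcal E^\circ_\tau$.

**Step 2. Products.**

**Proposition 4.3.** *When $Z$ is replaced by $Z\times\mathbb C$, where $\mathbb C$ has weight $w$, the defect $\mathcal K_\beta$ is multiplied by $(\zeta+w)/w$.*

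*Proof.* For $\mathcal G$ this is (5).

The matrix $\Pi$ is tensored with the unitriangular matrix of the falling factorials $w(w-1)\cdots(w-k+1)$. Hence $\mathcal E_\tau$ is divided by $1-t$ when the new ray is added to $\tau$. With $t=e^{-\zeta}$, the series $(1-t)^d\sum\mathcal E^\circ_\tau C_\tau$ is therefore multiplied by
$$\frac{1-e^{-\zeta-w}}{1-e^{-w}}=\frac{\zeta+w}{w}\exp\Big(-\frac\zeta2+\frac{\zeta^2+2\zeta w}{24}+\text{terms of degree}\ge4\Big).$$
The two displayed terms in the exponent cancel against the change of the prefactor of $\mathcal B$. The others do not affect $\mathcal B^{(1)}$. $\square$

**Step 3. One discriminant.** Put $c=(d-1)/2$, fix a large integer $r$, and put
$$c_r=\frac{(r-c)^2}4-\frac{d+1}{48}.$$

**Proposition 4.4.** *Suppose that the $b_a$ generate $N$ and that those in any proper face are linearly independent. Then*
$$F=\frac12\sum_{p\le r}\Big(p-\frac d2\Big)\log\delta_p+c_r\log E,\qquad H=\frac{\lambda_0}{24}\log E,\tag{7}$$
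*and all $\mathcal K_\beta$ vanish.*

*Proof.* Proper faces contribute nothing. By Proposition 3.2, $F$ is independent of $\lambda$ and $\mathcal G=\zeta F-H$. On the other side,
$$\mathcal B=e^{-(d\zeta^2+2\zeta\lambda_0)/24}\Big(\sum_{p\le r}e^{-(p-d/2)\zeta}\log\delta_p-\frac{e^{-(r-c)\zeta}}{2\sinh(\zeta/2)}\log E\Big).$$
Expanding, we see that the vanishing of $\mathcal K$ is equivalent to (7).

*(a) A rational 1-form.* For any frame $e$ write
$$\hbar\,d\mathcal I=(\mathsf A_0+\hbar\mathsf A_1+\dots)\,\mathcal I .$$
The matrices $\mathsf A_i$ are polynomial in $\lambda$. Put $\mu=\operatorname{diag}(\deg e_k-d/2)$ and
$$\eta=\frac1{48}\sum_\alpha d\log h_\alpha+\frac12\operatorname{tr}(R\,dU)-\frac12\operatorname{tr}(\mu\mathsf A_1)+\frac12\sum_{p\le r}\Big(p-\frac d2\Big)\,d\log\frac{e^{(p)}}{\kappa_p}.$$

This form does not depend on the frame. Indeed, replace $e$ by $g_0(1+\hbar\gamma+\dots)e$. Then $\operatorname{tr}(R\,dU)$ increases by $\operatorname{tr}(\gamma\mathsf A_0)$. Both this increment and $\operatorname{tr}(\mu\mathsf A_1)$ are polynomials of degree zero in $\lambda$, so we may compute them at $\lambda=0$. There $[g_0,\mu]=0$ and $[\mathsf A_0,\mu]=\mathsf A_0$. Hence $\operatorname{tr}(\mu\mathsf A_1)$ increases by
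$$\operatorname{tr}\big(\mu[\gamma,\mathsf A_0]+\mu\,dg_0\,g_0^{-1}\big)=\operatorname{tr}(\gamma\mathsf A_0)+\operatorname{tr}(\mu\,dg_0\,g_0^{-1}).$$
The last term is cancelled by the change of the $e^{(p)}$.

In a monomial frame $\eta$ is symmetric in the critical points, so it is rational in $q$ and $\lambda$. It does not depend on $\Sigma$. In a flat frame $\mathsf A_1=0$, and Proposition 1.1 together with (6) gives
$$\eta\equiv dF-\frac12\sum_{p\le r}\Big(p-\frac d2\Big)\,d\log\delta_p .\tag{8}$$

In particular $\eta$ depends on $\lambda$ only through constant terms. For any $q$ with $E\neq0$ and generic $\lambda$, the fibre of $\operatorname{Spec}S\to N_{\mathbb C}$ is reduced and lies in the torus. So $\eta$ is regular where $E\ne0$. The same is true of $\sum du_\alpha=\operatorname{tr}\mathsf A_0$.

We show in (b)–(d) that the forms
$$\eta-c_r\,d\log E\qquad\text{and}\qquad\sum_\alpha du_\alpha-\lambda_0\,d\log E$$
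have no pole along $E=0$. Their coefficients in the basis $d\log q_a$ are then Laurent polynomials in the $q^\beta$.

Formula (8) and Proposition 1.1 hold in every chamber, so these polynomials are supported in every Mori cone. The closures of the chambers cover the space of heights modulo linear functions. Hence the Mori cones meet only in $0$. The coefficients are therefore constant, and (7) follows.

*(b) The escaping critical point.* By our hypothesis on the faces, $E=0$ means that the hypersurface $f=0$ has a singular point in the torus. Since the $b_a$ generate $N$, at a general point of $E=0$ the hypersurface has exactly one singular point modulo scaling, and it is a node [GKZ, Chapter 1].

Fix such a point and any $a\in A$. Add $\epsilon$ to $q_a$ and put $x_0=x^{b_a}$. Choose Morse coordinates $x'$ at the node. Up to a constant the phase function becomes
$$x_0\Big(\epsilon+\frac12\sum_{i=1}^{d-1} x_i'^2\Big)-\lambda_0\log x_0-\varphi(x'),$$
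where $\varphi$ is linear in $\lambda$ and $\varphi(0)=0$.

Let $\lambda$ be generic. A critical point can go to infinity as $\epsilon\to0$ only along the ray $x'=0$. Near the ray there is exactly one such point, and it satisfies
$$x'=O(\epsilon),\qquad x_0\sim\lambda_0/\epsilon,\qquad h\sim\text{const}\cdot\epsilon^{1-d},\qquad u=\lambda_0\log\epsilon+\text{holomorphic}.$$
The other critical points tend bijectively to the non-degenerate critical points at $\epsilon=0$. In particular $\sum du_\alpha$ has a simple pole with residue $\lambda_0$.

Let $\mathcal O=\mathbb C[\epsilon]_{(\epsilon)}$. For $g\in S[\hbar]\otimes\mathcal O$ of degree $p$, let $\nu(g)x_0^p$ be its restriction to the ray at $\epsilon=\hbar=0$.

Near the escaping point, integrate first over $x'$ by stationary phase. Up to a constant, this replaces $g$ by $x_0^{p-c}e^{\chi/\hbar}$ times a power series in $\epsilon,\lambda/x_0,\hbar/x_0$ with constant term $\nu(g)$. Here $\chi=O(\lambda^2/x_0)$ is the critical value in $x'$.

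Integration by parts in $x_0$ replaces each factor $\epsilon$ by a series in $\lambda/x_0$ and $\hbar/x_0$ without constant term. So the asymptotic series of the integral of $g$ has the form
$$\nu(g)\,\mathcal J_p+\sum_{j\ge1}a_j(\lambda,\hbar)\,\mathcal J_{p-j},\qquad\mathcal J_k=\int x_0^{k-c}\,e^{(\epsilon x_0+\chi-\lambda_0\log x_0)/\hbar}\,\frac{dx_0}{x_0},\tag{9}$$
where $a_j$ is a homogeneous polynomial of degree $j$.

Substitute $x_0=v/\epsilon$. Then $\mathcal J_k$ becomes $\epsilon^{c-k}e^{u/\hbar}$ times a series in $\hbar$ with coefficients holomorphic in $\epsilon$. At $\epsilon=0$ this is Stirling's series for $\Gamma(k-c-\lambda_0/\hbar)$, which is proportional to
$$1-\hbar\,\frac{B_2(k-c)}{2\lambda_0}+\cdots.\tag{10}$$

*(c) A frame adapted to the node.* At $\hbar=0$ consider the graded ring $\mathcal R=(S\otimes\mathcal O)/(\lambda)$. It is Cohen–Macaulay of dimension one. Its spectrum consists of the $\epsilon$-axis and the ray, and it is reduced at the generic point of the ray.

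Since $\mathcal R$ has no embedded components, restriction to the ray embeds the $\epsilon$-torsion of $\mathcal R$ into $\mathbb C[x_0]$. The image is a graded ideal. It is non-zero because $\mathcal R_p$ is torsion for large $p$, and it is proper because $\mathcal R_0=\mathcal O$. So it equals $(x_0^{p_1+1})$ for some $p_1\ge0$.

Thus $\mathcal R_p$ is free for $p\le p_1$, and has torsion $\mathcal O/\epsilon$ for $p>p_1$. In particular $E$ vanishes to first order in $\epsilon$.

For $p>p_1$ let $g_p\in S\otimes\mathcal O$ lift the torsion generator with $\nu(g_p)=1$. Lift bases of free complements to the torsion. This gives a frame $e$ for small $\epsilon\neq0$. Some element $e_*$ of degree $p_1$ can be normalized so that $\nu(e_*)=1$, and we put $g_{p_1}=e_*$.

From every other $e_k$ subtract homogeneous $\mathbb C[\lambda,\hbar]$-multiples of the $g_p$, until its series (9) involves only the $\mathcal J_j$ with $j<p_1$. The result is still a frame for small $\epsilon\ne0$. The Koszul complex resolves $\mathcal R$, so $e^{(p)}/\kappa_p$ is a unit for $p\le p_1$ and has a simple zero for $p>p_1$.

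We claim that at $\epsilon=0$ the $e_k$ with $k\neq *$ form a basis of the functions on the remaining critical points. Their number is right. Together with the $g_p$ they generate $S\otimes\mathcal O$ over $\mathcal O[\lambda]$. For $p>p_1$ the element $\epsilon g_p$ vanishes in $\mathcal R$, so
$$\epsilon g_p=\ell\,g_{p-1}+(\text{a combination of the }e_k,\ k\ne*,\text{ and the }g_j,\ j<p-1),$$
where $\ell$ is linear in $\lambda$. Comparing the leading terms at the escaping point gives $\ell|_{\epsilon=0}=\lambda_0\ne0$. By induction, at $\epsilon=0$ every $g_p$ is a combination of the $e_k$ with $k\ne*$. This proves the claim.

*(d) The residue.* Put $s=c-p_1$, and list the escaping point last. By (b) and (c),
$$\mathcal I=\mathcal I^{reg}\cdot\operatorname{diag}(1,\dots,1,\epsilon^s)\,e^{U/\hbar},$$
where $\mathcal I^{reg}$ is an invertible series in $\hbar$ with coefficients holomorphic at $\epsilon=0$. At $\epsilon=0$ its last column has a single non-zero entry, in the row $*$.

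So the diagonal of $R$ is holomorphic. By (10), its last entry at $\epsilon=0$ is $-B_2(-s)/2\lambda_0$.

The connection matrix has a simple pole. Its residue is $\lambda_0+\hbar s$ times a projector whose only non-zero row is $*$. Hence $\operatorname{tr}(\mu\mathsf A_1)$ has the residue $(p_1-d/2)s=-(s+\frac12)s$.

All four terms of $\eta$ thus have at most simple poles. Their residues add up to
$$-\frac{d-1}{48}-\frac{s^2+s+\frac16}{4}+\frac{s(s+\frac12)}2+\frac{(r-c)^2-s^2}4=c_r .$$
Since $a$ was arbitrary, the proof is complete. $\square$

**Step 4. The general case.** We surround $\sigma$ by cells of the kind treated in Step 2.

**Lemma 4.5.** *Let $\bar\sigma$ be a strictly convex rational cone of full dimension in a lattice $\bar N$. There is a complete projective fan containing $\bar\sigma$ whose other maximal cones have the form $\tau+\langle v_1,\dots,v_j\rangle$. Here $\tau$ is a proper face of $\bar\sigma$, and the $v_i$ project to a basis of $\bar N/\bar N_\tau$.*

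*Proof.* For $\bar N=0$ there is nothing to prove. Otherwise choose a lattice vector $v$ with $-v$ interior to $\bar\sigma$. Begin with the fan whose maximal cones are $\bar\sigma$ and the $\tau+\langle v\rangle$, where $\tau$ is a facet. It is the fan over the faces of a pyramid, so it is projective.

At every stage all cones will have the form $\tau+\langle v_1,\dots,v_j\rangle$, with the $v_i$ independent modulo the span of $\tau$. Call the index of $\bar N_\tau+\sum\mathbb Zv_i$ in its saturation the *multiplicity* of the cone. Faces of a cone of multiplicity one have multiplicity one.

Among the cones of multiplicity $>1$, choose one for which the pair $(\dim\tau,\text{multiplicity})$ is lexicographically largest. It contains a lattice vector
$$v'=v_0+\sum c_iv_i,$$
where $v_0$ is in the relative interior of $\tau$, $0\le c_i<1$, and some $c_i\ne0$. Every cone containing $v'$ has multiplicity $>1$, and hence has the same $\tau$.

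The star subdivision at $v'$ replaces these cones by cones with a smaller $\tau$, or with the same $\tau$ and a smaller multiplicity. It preserves $\bar\sigma$ and projectivity. The process therefore terminates in the required fan. $\square$

**Proof of Theorem 4.1.** We use induction on $d$. For $d=1$ there are no non-zero degrees.

Fix $\beta\ne0$, and let $\tau_0$ be the smallest face containing all $b_a$ with $\beta_a\ne0$. Apply Lemma 4.5 to the image of $\sigma$ in $N/N_{\tau_0}$. Since $N_{\tau_0}$ contains a vector of degree one, the new ray generators lift to vectors of degree one in $N$. Add these lifts to $A$. Take as heights the values of a strictly convex support function of the fan in the lemma.

Now add further vectors of degree one, with very large heights. Choose them so that the enlarged set $A'$ generates $N$, and so that its convex hull is a simplex with no points of $A'$ on the boundary except the vertices. Adding a multiple of $\deg$ makes all heights positive. A small perturbation of the heights gives a simplicial fan which refines the subdivision and induces $\Sigma$ on $\sigma$.

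The heights are linear on $\tau_0$, so Proposition 4.2 applies to $A'$ and $\beta$. Its left side vanishes by Proposition 4.4.

The maximal cells containing the support of $\beta$ correspond to the maximal cones in Lemma 4.5. One of them is the original datum. The others are the data of products $Z_\tau\times\mathbb C^j$, where $\tau$ is a proper face of $\sigma$. Their defects vanish by induction and Proposition 4.3. Hence $\mathcal K_\beta=0$. $\square$

## 5. Duality and threefolds

**Reciprocity.** The determinants satisfy an analogue of Ehrhart reciprocity.

**Proposition 5.1.** $\ \mathcal E^\circ(t)=(-1)^{d+1}\mathcal E(t^{-1})$.

*Proof.* Let $S^\circ\subset S$ be spanned by the interior monomials. It is the canonical module of $S$. By the triangularity established in Step 1, $\Theta_0$ maps it onto the span of the interior $\phi_n$. Define $\delta^\circ_p$ and $\kappa_p^\circ$ from $S^\circ$ as $\delta_p$ and $\kappa_p$ were defined from $S$. In negative degrees put $\delta_p=\delta_p^\circ=1$.

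The map $\Theta_0$ takes the residue pairing to a pairing independent of $q$. Hence, up to a constant and a monomial, $\delta_p\delta^\circ_{d-p}$ is the determinant of
$$(S/\lambda S)_p\times(S^\circ/\lambda S^\circ)_{d-p}\to\mathbb C$$
with respect to $\kappa_p$ and $\kappa^\circ_{d-p}$.

Consider the Koszul complex of $\lambda$ on $\operatorname{Proj}S$, twisted by $\mathcal O(p)$. It is exact, and the determinant of its cohomology spectral sequence is the resultant, whatever $p$ is [GKZ, Chapter 3, §4]. By Serre duality the spectral sequence has two rows. One is the degree $p$ part of the Koszul complex of $S$. The other is dual to the degree $d-p$ part of the Koszul complex of $S^\circ$. The differential between their homology groups is inverse to the residue pairing.

Thus $\delta_p\delta^\circ_{d-p}=1/E$ for all $p\in\mathbb Z$, as it is for large $p$. Taking logarithms and summing against $t^{d-p}$ gives the proposition. $\square$

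**Proof of Corollary 0.3.** Here $d=5$, and $\rho$ is the interior point of the polytope. Every $b_a$ marks a ray, and every maximal cone of $\Sigma$ contains $\rho$. Let $P_\tau^\circ$ count the interior lattice points of $\tau^*$, so that $P_\tau(t^{-1})=(-1)^{e(\tau)}P^\circ_\tau(t)$. Put
$$\mathcal Z(t)=t^{-1}(1-t)^5\sum_\tau\mathcal E^\circ_\tau(t)P_\tau(t^{-1})=\sum_{p\ge0}z_pt^p .$$
The only finite pole of $\mathcal Z$ is a simple one at $t=1$, with residue
$$\Lambda=\sum_\tau(-1)^{e(\tau)}\operatorname{Vol}(\tau^*)\log E_\tau .$$

We have $\sum\mathcal E_\tau^\circ P_\tau=\sum\mathcal E_\tau P_\tau^\circ$, since both sides are sums over pairs of incident faces. So the two reciprocity laws give $\mathcal Z(t)=-t^3\mathcal Z(t^{-1})$. It follows that
$$z_p=-\Lambda\quad(p>3),\qquad z_p+z_{3-p}=-\Lambda\quad(0\le p\le 3).$$
By Theorem 0.2, $F^Y$ is the coefficient of $\varepsilon$ in $\frac12e^{-\varepsilon^2/8}t^{-3/2}\mathcal Z(t)$. This coefficient is
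$$F^Y=-\frac32z_0-\frac12z_1-\frac1{12}\Lambda .$$

It remains to identify $z_0$ and $z_1$. From the definition of $\mathcal Z$,
$$z_0=\log D_1^\circ,\qquad z_1=\log D^\circ_2-5\log D_1^\circ+\sum_{\tau\neq\sigma}(-1)^{e(\tau)}l^*(\tau^*)\log J_\tau .$$

By (3), $I_\rho$ is $y_\rho$ times the equivariant hypergeometric series of the hypersurface:
$$I_\rho=y_\rho\,I_0\Big(1+\hbar^{-1}\sum_a\xi_ay_a+\cdots\Big).$$
Here $I_0$ denotes the holomorphic period. Thus $D^\circ_1=I_0$.

The interior lattice points of degree two are the $\rho+b_a$. Modulo a multiple of $I_\rho$ we have
$$I_{\rho+b_a}=(\hbar q_a\partial/\partial q_a+y_a)\,I_\rho .$$
Row reduction gives $D_2^\circ=I_0^{\,h+5}J$, where
$$J=\det\big(\delta_{ab}+q_a\,\partial\xi_b/\partial q_a\big).$$
The $\xi_a$ depend only on the $h$ Novikov variables, so $J$ is the usual $h\times h$ Jacobian. Substitution into (4) proves the corollary. $\square$

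**What remains open.** Nefness is used to make $Z$ proper over $Z_0$. We do not know a substitute for Proposition 3.2 without it. Our formulas say nothing about insertions from the primitive cohomology of $Y$. Finally, we have proved the enumerative prediction of [BCOV]. The comparison of its right side with the analytic torsion of the mirror family is a separate problem. It is solved in [EFM] for hypersurfaces in projective spaces, and we do not address it here.
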